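\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{fact}[thm]{Fact}
\newtheorem{ques}[thm]{Question}

\title{A Hall-type Hajnal--Szemer\'edi theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a common generalisation of Hall's marriage theorem and the Hajnal--Szemer\'edi theorem. Let $G$ be a graph on $rk$ vertices and let $X$ be a set of $k$ vertices. Suppose that every vertex outside $X$ has degree at least $(r-1)k$, and that every non-empty $A\subseteq X$ has at least $(r-2)k+|A|$ neighbours outside $X$. Then $G$ has a perfect $K_r$-packing in which each clique contains exactly one vertex of $X$. The result is sharp and holds for all $r\ge2$ and $k\ge 1$. It yields a Chv\'atal-type characterisation of the degree sequences across the cut that force such a packing. We also obtain versions for several sets $X$ and for directed graphs. The proof is algebraic: it combines Dunkl operators with the GM-MDS theorem from coding theory.
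\end{abstract}

\maketitle

\section{Introduction}

\subsection{Perfect clique packings}
A \emph{perfect $K_r$-packing} in a graph $G$ is a partition of $V(G)$ into cliques of order $r$. The basic sufficient condition for one to exist is the following.

\begin{thm}[Hajnal and Szemer\'edi~\cite{hs}]\label{hs}
If $G$ has $rk$ vertices and $\delta(G)\ge (r-1)k$, then $G$ has a perfect $K_r$-packing.
\end{thm}

For perfect matchings, a minimum degree condition can be weakened to a condition on degree sums, on the degree sequence, or on the neighbourhoods of sets, as in Hall's theorem~\cite{hall}. Much less is known for larger cliques. Kierstead and Kostochka~\cite{kk} proved a degree sum version of Theorem~\ref{hs}. Very recently, Choi and Sieniawski~\cite{cs} proved the Chen--Lih--Wu conjecture, which determines the exceptions when the minimum degree is lowered by one, and DeBiasio~\cite{deb} gave a new short proof of Theorem~\ref{hs} itself. For degree sequences there is the following conjecture, which permits $k$ vertices of low degree.

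\begin{conj}[Balogh, Kostochka and Treglown~\cite{bkt}]\label{bkt}
Let $G$ be a graph on $rk$ vertices with degrees $d_1\le\dots\le d_{rk}$. If $d_i\ge (r-2)k+i$ for all $i<k$ and $d_{k+1}\ge (r-1)k$, then $G$ has a perfect $K_r$-packing.
\end{conj}

Treglown~\cite{tre} proved this asymptotically for each fixed $r$, using regularity and absorption. Li and Zhang~\cite{lz} proved it exactly for $r=3$.

In this paper we keep the second hypothesis of Conjecture~\ref{bkt}, so that the vertices of low degree lie in a set $X$ of size $k$, and we impose a Hall condition on $X$. A perfect $K_r$-packing is \emph{$X$-rooted} if each of its cliques contains exactly one vertex of $X$. We write $N_G(A)$ for the set of vertices with a neighbour in $A$.

\begin{thm}\label{main}
Let $r\ge 2$ and $k\ge 1$. Let $G$ be a graph on $rk$ vertices, let $X\subseteq V(G)$ have size $k$, and put $Y:=V(G)\setminus X$. Suppose that
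\begin{itemize}
\item[(i)] $d_G(y)\ge (r-1)k$ for all $y\in Y$;
\item[(ii)] $|N_G(A)\cap Y|\ge (r-2)k+|A|$ for all non-empty $A\subseteq X$.
\end{itemize}
Then $G$ has an $X$-rooted perfect $K_r$-packing.
\end{thm}

When $r=2$ and $Y$ is a clique, (ii) implies (i), and Theorem~\ref{main} is Hall's theorem for perfect matchings. When $X$ is completely joined to $Y$, it is Theorem~\ref{hs} for $K_{r-1}$-packings of $G[Y]$. In Section~\ref{secext} we show that (ii) cannot be relaxed for any single value of $|A|<k$, and that (i) cannot be relaxed when $r\ge3$.

Theorem~\ref{main} allows all $k$ vertices of $X$ to have degree $(r-2)k+1$, whereas for $k\ge 3$ Conjecture~\ref{bkt} allows only one vertex of such low degree. In this situation, a perfect $K_{r-1}$-packing of $G[Y]$ supplied by Theorem~\ref{hs} may offer each vertex of $X$ just one clique that it can join. The difficulty is to choose the packing so that these offers do not collide.

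We stress that we do not prove Conjecture~\ref{bkt}. The degrees in that conjecture include the edges inside $X$, and a perfect packing may be forced to use such edges. Theorem~\ref{main} settles the rooted form of the problem, in which they play no role. The two problems coincide when $X$ is independent.

\subsection{Degree sequences for rooted packings}
Chv\'atal~\cite{ch} found the best monotone degree sequence condition for Hamiltonicity, and an analogue for perfect $K_r$-packings was asked for in~\cite{tre} (see also~\cite{bkt}). Theorem~\ref{main} provides such an analogue for rooted packings.

Call $(G,X)$ an \emph{$(r,k)$-pair} if $G$ has $rk$ vertices, $|X|=k$, and every vertex of $Y:=V(G)\setminus X$ has degree at least $(r-1)k$. Its \emph{cross degree sequences} $a_1\le\dots\le a_k$ and $b_1\le\dots\le b_{(r-1)k}$ list, respectively, the numbers $|N_G(x)\cap Y|$ for $x\in X$ and the numbers $|N_G(y)\cap X|$ for $y\in Y$.

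\begin{thm}\label{chv}
Let $r\ge 2$ and $k\ge1$. For integers $0\le a_1\le\dots\le a_k\le (r-1)k$ and $0\le b_1\le\dots\le b_{(r-1)k}\le k$, the following are equivalent.
\begin{itemize}
\item[(a)] Every $(r,k)$-pair $(G,X)$ whose cross degree sequences are termwise at least $(a_i)$ and $(b_j)$ has an $X$-rooted perfect $K_r$-packing.
\item[(b)] For every $1\le i<k$, we have $a_i\ge (r-2)k+i$ or $b_{k-i+1}\ge k-i+1$.
\end{itemize}
\end{thm}

For example, an $(r,k)$-pair has a rooted perfect packing whenever each vertex has at most $k/2$ non-neighbours on the opposite side of the cut $(X,Y)$.

\subsection{Equitable colourings}
A proper $k$-colouring is \emph{equitable} if the sizes of its colour classes differ by at most one. Passing to the complement turns a perfect $K_r$-packing of a graph on $rk$ vertices into an equitable $k$-colouring. We deduce Theorem~\ref{main} from the following colouring theorem, which allows any number of exceptional sets. A set is \emph{rainbow} if its vertices receive distinct colours.

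\begin{thm}\label{colour}
Let $k\ge1$ and $m\ge0$. Let $H$ be a graph whose vertex set is partitioned into $X_1,\dots,X_m,Y$, with no edges between $X_i$ and $X_j$ for $i\ne j$. Suppose that
\begin{itemize}
\item[(i)] $d_H(y)\le k-1$ for all $y\in Y$;
\item[(ii)] for every $j$ and every non-empty $A\subseteq X_j$,
$$\Big|Y\cap\bigcap_{x\in A}N_H(x)\Big|\le k-|A|.$$
\end{itemize}
Then $H$ has an equitable $k$-colouring in which each $X_j$ is rainbow.
\end{thm}

Condition (ii) implies that $|X_j|\le k$, but it does not restrict the edges inside $X_j$. So the degrees may far exceed the bound $k-1$ in the colouring form of Theorem~\ref{hs}. Indeed, half of the vertices may have degree $2k-2$. To see this, take disjoint copies of the graph obtained by joining a clique of order $k$ to an independent set of order $k$ and deleting a perfect matching between the two.

\subsection{Perfect packings in directed graphs}
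Let $T_r$ be the transitive tournament of order $r$. Chang, DeBiasio, Kierstead, Wei and Yan~\cite{cdkwy} showed that the versions of Theorem~\ref{hs} and of its degree sum strengthening for $T_r$-packings can be reduced to the undirected theorems. A reduction in the same spirit applies here.

\begin{thm}\label{digraph}
Let $r\ge 2$ and $k\ge1$. Let $G$ be a digraph on $rk$ vertices, let $X\subseteq V(G)$ have size $k$, and put $Y:=V(G)\setminus X$. Suppose that
\begin{itemize}
\item[(i)] $d^-(y,X)+\max\{d^+(y,Y),d^-(y,Y)\}\ge (r-1)k$ for all $y\in Y$;
\item[(ii)] $|N^+(A)\cap Y|\ge (r-2)k+|A|$ for all non-empty $A\subseteq X$.
\end{itemize}
Then $V(G)$ can be covered by $k$ disjoint copies of $T_r$ whose sources are the vertices of $X$.
\end{thm}

\subsection{Organisation of the paper}
Section~\ref{secnot} fixes notation and Section~\ref{secext} contains the extremal examples. In Section~\ref{secder} we state two auxiliary results on polynomials and show how Theorems~\ref{main}--\ref{digraph} follow. The auxiliary results are proved in Sections~\ref{secdunkl} and~\ref{secmds}. Section~\ref{secend} makes two observations about the unrooted problem.

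\section{Notation and preliminaries}\label{secnot}

\subsection{Graphs and digraphs}
All graphs are finite and simple, and $[N]:=\{1,\dots,N\}$. Digraphs have no loops and at most one edge in each direction between two vertices. In a digraph, $d^+(v,S)$ and $d^-(v,S)$ count the outneighbours and inneighbours of $v$ in $S$, and $N^+(A)$ is the set of vertices receiving an edge from $A$. The \emph{source} of $T_r$ is its vertex of outdegree $r-1$.

\subsection{Polynomials}
All polynomials have complex coefficients unless stated otherwise. We write $\deg_zP$ for the degree of $P$ in the variable $z$, and $\partial_i$ for $\partial/\partial z_i$. The symmetric group $S_N$ acts on $\mathbb C[z_1,\dots,z_N]$ by permuting the variables, and $\sigma_{ij}$ interchanges $z_i$ and $z_j$. The irreducible $S_N$-module indexed by a partition $\tau=(\tau_1\ge\tau_2\ge\cdots)$ of $N$ is denoted by $S^\tau$. With this convention $S^{(N)}$ is the trivial module.

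Let $N=sk$. A point of $\mathbb C^N$ is \emph{$k$-balanced} if its coordinates take exactly $k$ distinct values, each exactly $s$ times. We think of these values as colours.

\section{Extremal examples}\label{secext}

The first construction is a rooted variant of~\cite[Proposition~17]{bkt}.

\begin{prop}\label{ext}
Let $r\ge2$ and $1\le i<k$. There is an $(r,k)$-pair $(G,X)$ with no perfect $K_r$-packing such that
\begin{itemize}
\item $i$ vertices of $X$ have exactly $(r-2)k+i-1$ neighbours in $Y$, and the other vertices of $X$ are adjacent to all of $Y$;
\item $k-i+1$ vertices of $Y$ have exactly $k-i$ neighbours in $X$, and the other vertices of $Y$ are adjacent to all of $X$;
\item condition {\rm(ii)} of Theorem~\ref{main} fails for just one set, and fails by one.
\end{itemize}
\end{prop}

\begin{proof}
Fix $A_0\subseteq X$ of size $i$. Partition $Y$ into sets $B,C,V_1,\dots,V_{r-2}$ with $|B|=k-i+1$, $|C|=i-1$ and $|V_j|=k$ for each $j$. Starting from the complete graph on $X\cup Y$, delete the edges inside $X$, the edges inside each $V_j$, and the edges between $A_0$ and $B$. Every vertex of $Y$ has at most $k-1$ non-neighbours, so we obtain an $(r,k)$-pair with the stated cross degrees. If $A\subseteq X$ is not contained in $A_0$, then $N_G(A)=Y$. If $A\subseteq A_0$ is non-empty, then $|N_G(A)|=(r-2)k+i-1$. So (ii) fails only for $A=A_0$.

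A copy of $K_r$ that meets $A_0$ has one vertex in $X$, none in $B$, and at most one in each $V_j$. It therefore meets $C$. Since $|C|<|A_0|$, disjoint copies of $K_r$ cannot cover $A_0$.
\end{proof}

Now let $r\ge3$, and delete from the complete graph on $X\cup Y$ all edges inside a set of $k+1$ vertices of $Y$. The resulting graph satisfies (ii), has minimum degree $(r-1)k-1$, and has no perfect $K_r$-packing. So the bound in Theorem~\ref{main}(i) is also best possible.

\section{Deriving Theorems~\ref{main}--\ref{digraph}}\label{secder}

\subsection{The auxiliary results}
The first auxiliary result turns bounds on the degrees of a polynomial into a balanced point at which it does not vanish. We derive it from Dunkl's work on singular polynomials in Section~\ref{secdunkl}.

\begin{lemma}\label{balanced}
Let $s,k\ge1$ and $N=sk$. Let $P\in\mathbb C[z_1,\dots,z_N]$ be non-zero, with $\deg_{z_i}P\le k-1$ for all $i$. Then $P(a)\ne0$ for some $k$-balanced point $a$.
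\end{lemma}

The usual way to encode the colourings of $H$ is through the graph polynomial $\prod_{uv\in E(H)}(z_u-z_v)$; see Alon and Tarsi~\cite{at}. In the setting of Theorem~\ref{colour} this polynomial may have degree $2k-2$ in a variable, which is too large for Lemma~\ref{balanced}. We therefore replace all the factors involving $X_j$ by a single determinant. The determinant forces $X_j$ to be rainbow at no cost in degree. In exchange, it certifies only that \emph{some permutation} of the colours on $X_j$ is proper. This suffices, because permuting colours among vertices does not change the sizes of the colour classes.

The second auxiliary result, proved in Section~\ref{secmds}, says that the Hall condition allows us to make the determinant non-zero.

\begin{lemma}\label{det}
Let $X$ and $Y$ be disjoint finite sets with $X\neq\emptyset$. For each $x\in X$ let $S_x\subseteq Y$, and suppose that $|\bigcap_{x\in A}S_x|\le k-|A|$ for all non-empty $A\subseteq X$. Then there are polynomials $g_x\in\mathbb C[t]$ of degree $k-1-|S_x|$ such that
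\begin{equation}\label{Q}
Q:=\det\Big(g_x(z_w)\prod_{y\in S_x}(z_w-z_y)\Big)_{x,w\in X}
\end{equation}
is a non-zero polynomial in the variables $z_v$, $v\in X\cup Y$.
\end{lemma}

\subsection{The colouring theorem}

\begin{proof}[Proof of Theorem~\ref{colour}]
We may assume that $H$ and all the sets $X_j$ are non-empty. We may also assume that $|V(H)|=sk$ for some $s\ge1$. Otherwise, add a disjoint clique of suitable order less than $k$ and place its vertices in $Y$. The hypotheses still hold, and deleting this clique at the end removes at most one vertex from each colour class.

Take a variable $z_v$ for each $v\in V(H)$. For $x\notin Y$ put $S_x:=N_H(x)\cap Y$. By (ii), Lemma~\ref{det} applies to each $X_j$ and gives a non-zero polynomial $Q_j$ of the form~(\ref{Q}). Orient the edges of $H[Y]$ arbitrarily and define the non-zero polynomial
$$P:=\prod_{uv\in E(H[Y])}(z_u-z_v)\cdot\prod_{j=1}^mQ_j.$$

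We claim that $\deg_{z_v}P\le k-1$ for every vertex $v$. If $w\in X_j$, then $z_w$ occurs only in $Q_j$, and only in column $w$ of its matrix. Each entry of that column has degree $k-1$ in $z_w$, so $\deg_{z_w}P\le k-1$. Now let $y\in Y$. In the matrix defining $Q_j$, the entries of row $x$ have degree one in $z_y$ if $xy\in E(H)$, and do not involve $z_y$ otherwise. Hence, by (i),
$$\deg_{z_y}P\le |N_H(y)\cap Y|+\sum_{j=1}^m|N_H(y)\cap X_j|=d_H(y)\le k-1.$$

By Lemma~\ref{balanced}, there is a $k$-balanced point $a=(a_v)_{v\in V(H)}$ with $P(a)\ne0$. Fix $j$. Since $Q_j(a)\ne0$, the values $a_w$ for $w\in X_j$ are distinct, as otherwise two columns would coincide. Moreover, some term in the expansion of the determinant is non-zero. So there is a permutation $\pi_j$ of $X_j$ such that
\begin{equation}\label{perm}
a_{\pi_j(x)}\ne a_y\qquad\text{for all }x\in X_j\text{ and }y\in S_x.
\end{equation}

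Give each $y\in Y$ the colour $a_y$, and give each $x\in X_j$ the colour $a_{\pi_j(x)}$. This assignment is a rearrangement of $a$, so it uses $k$ colours, each $s$ times. Edges inside $Y$ are properly coloured because the corresponding linear factors of $P$ do not vanish at $a$. Edges between $X_j$ and $Y$ are properly coloured by~(\ref{perm}). Each $X_j$ is rainbow, so the edges inside it are properly coloured too. As $H$ has no other edges, this is the required colouring.
\end{proof}

\subsection{The packing theorems}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $H$ be the complement of $G$. Each $y\in Y$ satisfies $d_H(y)\le rk-1-(r-1)k=k-1$. For non-empty $A\subseteq X$,
$$\Big|Y\cap\bigcap_{x\in A}N_H(x)\Big|=(r-1)k-|N_G(A)\cap Y|\le k-|A|.$$
Apply Theorem~\ref{colour} with $m=1$ and $X_1=X$. The $k$ colour classes are copies of $K_r$ in $G$. Since $X$ is rainbow and $|X|=k$, each of them contains exactly one vertex of $X$.
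\end{proof}

\begin{proof}[Proof of Theorem~\ref{chv}]
Suppose that (b) fails for some $i$. Then $a_i\le (r-2)k+i-1$ and $b_{k-i+1}\le k-i$. So the pair in Proposition~\ref{ext} has cross degree sequences termwise at least the given ones, and (a) fails.

Conversely, suppose that (a) fails, as witnessed by $(G,X)$. By Theorem~\ref{main}, some non-empty $A\subseteq X$, of size $i$ say, has at most $(r-2)k+i-1$ neighbours in $Y$. Thus $a_i\le(r-2)k+i-1$. Also, at least $k-i+1$ vertices of $Y$ have no neighbour in $A$, and so $b_{k-i+1}\le k-i$. Finally, $i<k$, because a vertex of $Y$ has at most $k-1$ non-neighbours. Hence (b) fails.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{digraph}]
Choose a linear order of $Y$ that maximises the number of edges of $G[Y]$ directed forwards (a \emph{median order}). Each $y\in Y$ is incident with at least $\max\{d^+(y,Y),d^-(y,Y)\}$ forward edges of $G[Y]$, since otherwise moving $y$ to the start or to the end would increase their number. Extend the order to $V(G)$ by placing $X$ before $Y$, and let $G'$ be the undirected graph formed by the forward edges of $G$. Then
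$$d_{G'}(y)\ge d^-(y,X)+\max\{d^+(y,Y),d^-(y,Y)\}\ge(r-1)k$$
for all $y\in Y$, and $N_{G'}(A)\cap Y=N^+(A)\cap Y$ for all $A\subseteq X$. By Theorem~\ref{main}, $G'$ has an $X$-rooted perfect $K_r$-packing. The forward edges of each clique form a copy of $T_r$ whose source is its vertex in $X$.
\end{proof}

\section{Dunkl operators and balanced points}\label{secdunkl}

\subsection{Outline of the proof of Lemma~\ref{balanced}}
Fix $s\ge2$ and $N=sk$. For $i\in[N]$ and $P\in\mathbb C[z_1,\dots,z_N]$, put
$$D_iP:=s\,\partial_iP-\sum_{j\ne i}\frac{P-\sigma_{ij}P}{z_i-z_j}.$$
Each quotient is a polynomial, since its numerator vanishes when $z_i=z_j$. Up to the factor $s$, these are the operators of Dunkl~\cite{dunkl89} with parameter $-1/s$.

We shall see that $D_i$ takes a counterexample to Lemma~\ref{balanced} either to zero or to a counterexample of smaller degree. So a counterexample of least degree is annihilated by every $D_i$. Such polynomials are called \emph{singular}, and Dunkl determined which representations of $S_N$ they can form. By examining one leading coefficient, we show that none of these representations is compatible with our degree bound.

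\subsection{Tools for the proof of Lemma~\ref{balanced}}
The following lemma is known in the theory of rational Cherednik algebras; see Etingof and Stoica~\cite{es} and Feigin~\cite{feigin}. We include its short proof.

\begin{lemma}\label{invariant}
If $P$ vanishes at every $k$-balanced point, then so does $D_iP$.
\end{lemma}

\begin{proof}
Let $a$ be $k$-balanced and put $C:=\{j: a_j=a_i\}$, so that $|C|=s$. If $j\notin C$, then $P(a)=(\sigma_{ij}P)(a)=0$ and $a_i\ne a_j$, so the quotient indexed by $j$ vanishes at $a$. If $j\in C\setminus\{i\}$, then this quotient takes the value $(\partial_iP-\partial_jP)(a)$. Therefore
$$(D_iP)(a)=s\,\partial_iP(a)-\sum_{j\in C\setminus\{i\}}(\partial_iP-\partial_jP)(a)=\sum_{j\in C}\partial_jP(a).$$
Let $\mathbf 1_C$ be the indicator vector of $C$. The last sum is the derivative of $t\mapsto P(a+t\mathbf 1_C)$ at $t=0$. It is zero, because $a+t\mathbf 1_C$ is $k$-balanced for all small $t$.
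\end{proof}

We need only the following part of Dunkl's classification of singular polynomials, specialised to the parameter $-1/s$.

\begin{thm}[Dunkl~\cite{dunkl05}]\label{singular}
Let $N\ge s\ge2$. Let $M$ be an irreducible $S_N$-module of homogeneous polynomials of positive degree in $z_1,\dots,z_N$, all annihilated by $D_1,\dots,D_N$. Then $M\cong S^\tau$, where $\tau$ has at least two parts, $s$ divides $\tau_1+1$, and $\tau_2<s$.
\end{thm}

We also use a standard property of Jucys--Murphy elements; see~\cite{murphy}.

\begin{fact}\label{jm}
Every eigenvalue of $J:=\sum_{j<N}\sigma_{jN}$ on $S^\tau$ is equal to $\tau_i-i$ for some $i$ with $\tau_i>0$.
\end{fact}

\subsection{Proof of Lemma~\ref{balanced}}
If $s=1$, then the $k$-balanced points are those with distinct coordinates. They are dense in $\mathbb C^N$, so the lemma holds. Assume that $s\ge2$.

Let $W$ be the space of polynomials that have degree at most $k-1$ in each variable and vanish at every $k$-balanced point. Suppose that $W\ne\{0\}$. The set of $k$-balanced points is invariant under permutations of the coordinates and under multiplication by non-zero scalars. Hence $W$ is $S_N$-invariant and contains the homogeneous components of each of its members.

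Let $d$ be minimal such that the homogeneous part $W_d$ of degree $d$ is non-zero. Clearly $d\ge1$. The operator $D_i$ lowers the total degree by one and preserves the property of having degree at most $k-1$ in each variable. Together with Lemma~\ref{invariant}, this gives $D_iW_d\subseteq W_{d-1}=\{0\}$ for all $i$. Choose an irreducible $S_N$-submodule $M\subseteq W_d$. Then $M\cong S^\tau$ for some $\tau$ as in Theorem~\ref{singular}.

Let $\ell$ be the largest degree in $z_N$ of a member of $M$. Since $M$ is $S_N$-invariant and $d\ge1$, we have $1\le \ell\le k-1$. For $P\in M$, let $L(P)\in\mathbb C[z_1,\dots,z_{N-1}]$ be the coefficient of $z_N^\ell$ in $P$. Thus $L$ is a non-zero linear map on $M$.

Let $P\in M$ and $j<N$. The polynomial $P-\sigma_{jN}P$ lies in $M$, and so has degree at most $\ell$ in $z_N$. It follows that the coefficient of $z_N^{\ell-1}$ in $(P-\sigma_{jN}P)/(z_N-z_j)$ is $L(P-\sigma_{jN}P)$. Comparing coefficients of $z_N^{\ell-1}$ in the identity $D_NP=0$, we obtain
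$$0=s\ell\,L(P)-\sum_{j<N}L(P-\sigma_{jN}P)=L(JP)-(N-1-s\ell)L(P).$$
Put $\theta:=N-1-s\ell=s(k-\ell)-1$. The non-zero map $L$ vanishes on the image of $J-\theta$ acting on $M$. So $J-\theta$ is not surjective, and $\theta$ is an eigenvalue of $J$ on $M$. By Fact~\ref{jm}, $\theta=\tau_i-i$ for some $i$.

If $i=1$, then $\tau_1=s(k-\ell)$. This is impossible, since $s\ge2$ divides $\tau_1+1$. If $i\ge2$, then $\theta\le\tau_2-2\le s-3$. This is also impossible, since $\ell\le k-1$ gives $\theta\ge s-1$. Hence $W=\{0\}$, as required. \qed

\section{The GM-MDS theorem and determinants}\label{secmds}

The next result was conjectured by Dau, Song and Yuen~\cite{dsy}, in their study of codes whose generator matrices have prescribed zero entries. It was proved independently by Lovett~\cite{lovett} and by Yildiz and Hassibi~\cite{yh}.

\begin{thm}[GM-MDS theorem~\cite{lovett,yh}]\label{gm}
Let $R_1,\dots,R_k$ be subsets of a finite set $U$, each of size $k-1$, such that $|\bigcap_{i\in I}R_i|\le k-|I|$ for all non-empty $I\subseteq[k]$. Let $\alpha_u$, $u\in U$, be indeterminates. Then the $k$ polynomials
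$$\prod_{u\in R_i}(t-\alpha_u),\qquad i\in[k],$$
are linearly independent over the field $\mathbb C(\alpha_u: u\in U)$.
\end{thm}

\begin{proof}[Proof of Lemma~\ref{det}]
The hypothesis gives $|X|\le k$ and $|S_x|\le k-1$ for each $x$. Identify $X$ with a subset of $[k]$, and put $S_i:=\emptyset$ for $i\in[k]\setminus X$. Enlarge each $S_i$ to a set $R_i$ of size $k-1$ by adding new elements, using different new elements for different $i$. Let $U$ consist of $Y$ and all the new elements. Intersections of two or more of the sets are unchanged, so $R_1,\dots,R_k$ satisfy the hypothesis of Theorem~\ref{gm}.

Thus the determinant of the $k\times k$ matrix of coefficients of the polynomials $\prod_{u\in R_i}(t-\alpha_u)$ is a non-zero polynomial in the $\alpha_u$. Choose complex numbers $a_u$, $u\in U$, at which it does not vanish. Then the polynomials
$$f_x(t):=\prod_{u\in R_x}(t-a_u),\qquad x\in X,$$
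are linearly independent over $\mathbb C$. Equivalently, the vectors $(f_x(c))_{x\in X}$, for $c\in\mathbb C$, span $\mathbb C^X$. So there are complex numbers $c_w$, $w\in X$, with $\det(f_x(c_w))_{x,w\in X}\ne0$.

Set $g_x(t):=\prod_{u\in R_x\setminus S_x}(t-a_u)$, which has degree $k-1-|S_x|$. Substituting $z_y=a_y$ for $y\in Y$ and $z_w=c_w$ for $w\in X$ in~(\ref{Q}) gives $\det(f_x(c_w))_{x,w\in X}$. Hence $Q\ne0$.
\end{proof}

\section{Remarks on the unrooted problem}\label{secend}

Balogh, Kostochka and Treglown also proposed a Chv\'atal-type strengthening of Conjecture~\ref{bkt}, in the arXiv version of~\cite{bkt}.

\begin{ques}\label{ques}
Let $G$ be a graph on $n=rk$ vertices with degrees $d_1\le\dots\le d_n$. Suppose that for each $i\le k$ we have $d_i\ge(r-2)k+i$ or $d_{n-i(r-1)+1}\ge n-i$. Must $G$ have a perfect $K_r$-packing?
\end{ques}

Nothing is gained here by assuming that $n$ is large. This is one reason to look for methods that, like ours, apply to graphs of every order.

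\begin{prop}
Fix $r\ge2$. If Question~\ref{ques} has a positive answer for all sufficiently large $k$, then it has a positive answer for all $k$.
\end{prop}

\begin{proof}
Let $G$ be a counterexample on $n=rk$ vertices. Form $G'$ by adding an isolated vertex $x$, and then $r-1$ further vertices adjacent to all other vertices. The only copy of $K_r$ containing $x$ consists of the $r$ new vertices, so $G'$ has no perfect $K_r$-packing.

Put $n':=n+r$. The degree sequence of $G'$ has $d'_1=r-1$ and $d'_{i+1}=d_i+r-1$ for $i\in[n]$, and its last $r-1$ terms equal $n'-1$. So the second alternative holds for $G'$ at index $1$. Let $i\le k$. If $d_i\ge(r-2)k+i$, then $d'_{i+1}\ge(r-2)(k+1)+(i+1)$. Otherwise,
$$d'_{n'-(i+1)(r-1)+1}=d_{n-i(r-1)+1}+r-1\ge n'-(i+1).$$
Thus $G'$ is a counterexample on $r(k+1)$ vertices. Iterating gives arbitrarily large counterexamples.
\end{proof}

Finally, Conjecture~\ref{bkt} cannot be proved simply by extending Lemma~\ref{balanced} to the degree sequences that the conjecture allows. For $r=k=2$ the complement of $G$ may have degrees $2,2,1,1$. The polynomial
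$$(z_1-z_2)(z_1+z_2-z_3-z_4)$$
has exactly these degrees in its four variables, and it vanishes at every $2$-balanced point. An algebraic proof of the conjecture would therefore have to use more about the graph polynomial than its degrees.

\end{document}
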